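\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\FF}{{\mathbb F}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\MM}{{\mathbb M}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\bG}{{\bf G}}
\newcommand{\bH}{{\bf H}}
\newcommand{\bK}{{\bf K}}
\newcommand{\bS}{{\bf S}}
\newcommand{\bT}{{\bf T}}
\newcommand{\bB}{{\bf B}}
\newcommand{\bU}{{\bf U}}
\newcommand{\bt}{{\bf t}}
\newcommand{\bw}{{\bf w}}
\newcommand{\one}{{\bf 1}}
\newcommand{\IC}{\mathrm{IC}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\str}{str}

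\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Jordan decomposition and Galois action]
{Jordan decomposition and Galois action on characters of finite reductive groups with arbitrary center}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For any connected reductive group over any finite field, we construct a Jordan decomposition of characters which is equivariant for automorphisms, and on which every Galois automorphism acts by an explicit formula. In particular, the real-valued irreducible characters are parametrized with no hypothesis on the center or on centralizers.
\end{abstract}

\maketitle

\section{Introduction}

Consider a connected reductive group $\bG$ over $\FF_q$ with Frobenius morphism $F$ and dual group $\bG^*$. Lusztig's Jordan decomposition \cite{Lu84,Lu88} labels the irreducible characters of $\bG^F$ by conjugacy classes of pairs $(s,\nu)$, with $s\in\bG^{*F^*}$ semisimple and $\nu$ a unipotent character of $C_{\bG^*}(s)^{F^*}$. We determine how Galois automorphisms act on these labels, for every $\bG$ and every $q$. Such information is needed, for instance, in work on the McKay--Navarro conjecture, where the relevant groups are simply connected and often have disconnected center.

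When $Z(\bG)$ is connected, Srinivasan and Vinroot treated complex conjugation \cite{SV1} and then all Galois automorphisms \cite{SV2}, using the uniqueness theorem of Digne and Michel \cite{DM90}. Schaeffer Fry, Taylor and Vinroot \cite{SFTV} extended this to those $s$ with $C_{\bG^*}(s)^{F^*}\subseteq C^\circ_{\bG^*}(s)$. For other $s$ a Galois-equivariant Jordan decomposition need not exist. Symplectic and special orthogonal groups were studied by Schaeffer Fry and Taylor \cite{SFT}. Ruhstorfer \cite{Ru} recently showed that equivariance is restored for $\mathrm{Sp}_{2m}(q)$ if Galois automorphisms are corrected by diagonal automorphisms so as to fix the semisimple characters, and suggested that his results should adapt to other types. We show that this correction suffices in general. Our bijections are at the same time equivariant for automorphisms of the group. For automorphisms alone, such results are due to Sp\"ath \cite{Sp} and, with endoscopic groups in place of centralizers, to Eteve \cite{Et}; see also \cite{AM}.

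Section \ref{Prelim} contains notation and two lemmas on characters. In Section \ref{Hecke} we recover the representations of $\bG^F$ from the monodromic Hecke category of Lusztig and Yun. The idea of obtaining a Jordan decomposition from a twisted center or trace of this category, normalized by a Whittaker datum, belongs to \cite{Lu15,LY,Et}; see also \cite{BN,GRV}. We need, and prove, a version which involves only semisimple complexes. The step that gives access to Galois automorphisms is in Section \ref{Rational}. There we use algebraic cycles to make all of $\Aut(\CC)$ act on the Hecke category, compatibly with its action on characters. The bijections are built in Sections \ref{Jord} and \ref{Main}.

Our main result, Theorem \ref{MainThm}, may be summarized as follows. Let $\chi$ have label $(s,\nu)$, and let $\sigma$ raise roots of unity to the $k$th power. Then
$$ {}^\sigma\chi \ \text{ has label } \ \bigl(s^k,\ {}^\sigma\nu\cdot\omega_s(z_\sigma)\bigr).$$
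Here $z_\sigma=\prod_{\alpha>0}\alpha^\vee(-1)$ if $k$ is not a square in $\FF_q$, and $z_\sigma=1$ otherwise, and $\omega_s(z)$ is the usual linear character of the component group of $C_{\bG^*}(s)$ attached to $z\in Z(\bG)$. Taking for $\sigma$ complex conjugation, $\chi$ is real-valued exactly when $(s,\nu)$ is conjugate to $(s^{-1},\bar\nu\,\omega_s(z_\sigma))$.

\section{Preliminaries}\label{Prelim}

Let $\FF$ be an algebraic closure of $\FF_q$, of characteristic $p$. We fix a prime $\ell\ne p$, isomorphisms $\overline{\QQ}_\ell\cong\CC$, $\QQ_\ell(1)\cong\QQ_\ell$ and $\FF^\times\cong(\QQ/\mathbb Z)_{p'}$, and an embedding $\FF^\times\to\CC^\times$. Standard facts on characters may be found in \cite{Bo,DM20}.

Let $\bT\subseteq\bB=\bU\bT$ be an $F$-stable maximal torus and Borel subgroup of $\bG$, with roots $\Phi\supseteq\Phi^+$ and Weyl group $W$, and let $\bT^*\subseteq\bB^*$ be the dual pair. We identify $X(\bT)=Y(\bT^*)$, and we identify the two Weyl groups through their actions on this lattice. Thus $F^*\mu=\mu\circ F$ and $(wF)^*=F^*w^{-1}$. Put $n=|\bG^F|_{p'}$. An element $\lambda$ of the $n$-torsion subgroup $\bT^*[n]$ is the class of some $\mu/n$ with $\mu\in X(\bT)$, and we identify it with the restriction of $\mu$ to $\bT[n]$. If $(wF)^*\lambda=\lambda$, we write $R_w(\lambda)$ for the Deligne--Lusztig character $R_{\bT^{wF}}^{\bG^F}(\hat\lambda)$.

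For semisimple $s\in\bG^{*F^*}$, let $\cE(\bG^F,s)$ be the rational Lusztig series. If $\bK$ is a possibly disconnected reductive group, $\cE(\bK^F,1)$ is the set of irreducible characters lying over unipotent characters of $\bK^{\circ F}$. The component group of $C_{\bG^*}(s)$ is abelian. After conjugating $s$ to $\lambda=\mu/n$, its elements are represented by elements $a\in W$ fixing $\lambda$, and each $z\in Z(\bG)$ defines a linear character of it by
\begin{equation}\label{omega}
\omega_s(z)(a)=\Bigl(\frac{a\mu-\mu}{n}\Bigr)(z).
\end{equation}
We view $\omega_s(z)$ as a character of $C_{\bG^*}(s)^{F^*}$. An exponent $\pm1$ below always denotes a sign which depends only on the conventions for duality and for left and right actions. Its value plays no role in the Galois action, where $z^2=1$.

For $\sigma\in\Aut(\CC)$, choose an integer $k$ such that $\sigma(\zeta)=\zeta^k$ whenever $\zeta^{2pn}=1$. Since ${}^\sigma R_w(\lambda)=R_w(\lambda^k)$, we have ${}^\sigma\cE(\bG^F,s)=\cE(\bG^F,s^k)$. Let $\eta$ be the sum of the positive coroots. Put $z_\sigma=\eta(-1)$ if $k$ is not a square in $\FF_q$, and $z_\sigma=1$ otherwise.

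Fix a Gelfand--Graev character $\Gamma=\Ind_{\bU^F}^{\bG^F}(\psi)$. It has exactly one constituent in $\cE(\bG^F,s)$, whose Alvis--Curtis dual is, up to sign, a semisimple character $\rho_s\in\cE(\bG^F,s)$. The multiplicity of $\rho_s$ is the same in all Deligne--Lusztig characters of the series, and is $1$ or $-1$ \cite[Chapter 12]{DM20}. The following observation is well known (compare \cite{SFT,Ru}).

\begin{lemma}\label{GG}
There is $t\in\bT$ with $t^{-1}F(t)=z_\sigma$ and ${}^\sigma\rho_s\circ\ad t=\rho_{s^k}$ for all $s$.
\end{lemma}
\begin{proof}
Take $t=\eta(u)$ with $u^2=k^{-1}$ in $\FF$. Then $t^{-1}F(t)=\eta(u^{q-1})=z_\sigma$, and every simple root takes the value $k^{-1}$ on $t$. Hence $\psi^k\circ\ad t=\psi$, and so ${}^\sigma\Gamma\circ\ad t=\Gamma$. Duality commutes with $\sigma$ and with $\ad t$, and $\ad t$ preserves each series.
\end{proof}

The morphisms $F$ and $F^*$ induce mutually inverse permutations of the Dynkin diagram. The next lemma compensates for this. Let $\bH$ be a pinned adjoint semisimple group with split Frobenius morphism $F_q$. Let $c$ be a pinned automorphism, and let a finite abelian group $A$ act by pinned automorphisms commuting with $c$. Put $H_c=\bH^{cF_q}$.

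We use two facts \cite[Theorems 2.4 and 2.5]{Ma}. When $\bH$ is simple, a unipotent character of $H_c$ extends to its stabilizer in the extension of $H_c$ by field and graph automorphisms. Moreover it is fixed by all field automorphisms, and in untwisted type $D_4$ its stabilizer in the graph automorphism group $S_3$ has order $2$ or $6$.

\begin{lemma}\label{Invert}
There are bijections $\iota:\cE(H_c\rtimes A,1)\to\cE(H_{c^{-1}}\rtimes A,1)$ which commute with $\Aut(\CC)$, and with pinned bijective isogenies that intertwine the data $(c,A)$. They satisfy $\iota(1)=1$, $\iota(\nu\xi)=\iota(\nu)\xi^{-1}$ for $\xi\in\Irr(A)$, and, for all $y$ in the Weyl group,
$$\langle\Res\nu,R_y(1)\rangle_{H_c}=\langle\Res\iota(\nu),R_{y^{-1}}(1)\rangle_{H_{c^{-1}}}.$$
\end{lemma}
\begin{proof}
Suppose first that $c$ permutes the $m$ simple factors transitively. Let $C$ be its centralizer among the pinned automorphisms. If $c^m\neq1$ then $C=\langle c\rangle$. If $c^m=1$ then $C=\langle c\rangle\times C_1$, where $C_1$ is the graph automorphism group of one factor. Choose a pinned automorphism $\delta$ with $\delta c\delta^{-1}=c^{-1}$, which is the identity on some factor if $c^m=1$. It is unique up to a power of $c$, and it centralizes $C_1$.

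A unipotent character $\theta$ of $H_c$ is fixed by $c$, which acts as a field automorphism, and $\theta$ has an extension $\hat\theta$ to $H_c\rtimes C_\theta$. Transport by $\delta$ gives a unipotent character $\theta'$ of $H_{c^{-1}}$ and an extension $\hat\theta'$ to $H_{c^{-1}}\rtimes C_\theta$. These do not depend on $\delta$. A pinned isogeny intertwining the automorphisms $c$ acts alike on all factors, so it carries a choice of $\delta$ to another. Thus $\hat\theta\mapsto\hat\theta'$ commutes with such isogenies, and clearly with $\Aut(\CC)$. Since $(C_1)_\theta$ is never of order $3$, the automorphism $\delta$ inverts every linear character $\xi$ of $C_\theta$. Hence $(\hat\theta\xi)'=\hat\theta'\xi^{-1}$.

For the multiplicities, we must see that $\delta(yc)\delta^{-1}$ is conjugate to $(yc)^{-1}$ under the Weyl group. Taking $m$th powers and projecting to a factor stable under $\delta$ reduces this to $m=1$. Then the group generated by the Weyl group, $c$ and $\delta$ is isomorphic to a Weyl group (of type $F_4$ in the case of triality). So $yc$ is conjugate in it to its inverse. Multiplying the conjugating element by a power of $yc$ puts it in the coset of $\delta$, as required.

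In general write $\theta=\bigotimes_O\theta_O$, where $O$ runs over the $c$-orbits of simple factors. Then $\theta\mapsto\theta'=\bigotimes_O\theta'_O$ is $A$-equivariant. Choose an $A_\theta$-invariant family of extensions $\hat\theta_O$ as above. For one $O$ in each $A_\theta$-orbit, pull $\hat\theta_O$ back to $H_c\rtimes A_{\theta,O}$ and apply tensor induction to $H_c\rtimes A_\theta$. The product of the results is an extension $\hat\theta$ of $\theta$. The family $(\hat\theta'_O)$ gives $\hat\theta'$ in the same way. By Clifford theory we may define a bijection by
$$\iota\bigl(\Ind(\hat\theta\xi)\bigr)=\Ind(\hat\theta'\xi^{-1}),\qquad \xi\in\Irr(A_\theta).$$
Changing the family multiplies $\hat\theta$ and $\hat\theta'$ by mutually inverse linear characters. So $\iota$ is independent of all choices, and its properties follow from the transitive case.
\end{proof}

\section{The Hecke category and its trace}\label{Hecke}

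In Sections \ref{Hecke}--\ref{Jord} we treat two situations at once.
\begin{enumerate}
\item[(I)] $\bK=\bG$, with $n$ as above.
\item[(II)] $n=1$ and $\bK=\bK^\circ\rtimes A$. Here $\bK^\circ$ is connected reductive with Frobenius morphism $F$ and $F$-stable pair $\bT\subseteq\bB$, and $A$ is a finite abelian group fixed pointwise by $F$, normalizing $\bT$ and $\bB$, and faithful on $\bT$.
\end{enumerate}
In case (II) we put $W=N_\bK(\bT)/\bT$, give the elements of $A$ length zero, and let $R_w(1)$ denote the Deligne--Lusztig character induced up to $\bK^F$.

Let $\bB_n=\bU\rtimes\bT$ be the cover of $\bB$ given by $(u,t)\mapsto ut^n$. Then $\cF=[\bK/\bB_n]$ is a smooth proper Deligne--Mumford stack, of dimension $d$ say, on which $F$ is a universal homeomorphism. Put $\cZ_m=[\bK\backslash\cF^m]$ and $\cZ=\cZ_2=[\bB_n\backslash\bK/\bB_n]$. Complexes on $\cZ$ have the convolution $X*Y=p_{13*}(p_{12}^*X\otimes p_{23}^*Y)$. Its unit $\one$ is the direct image of the constant sheaf under the diagonal $\cZ_1\to\cZ$.

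The stratum of $\cZ$ indexed by $w\in W$ carries one rank one local system for each left monodromy $\lambda\in\Irr(\bT[n])$. Let $\Delta_{\lambda,w}$ and $\IC_{\lambda,w}$ be its extension by zero and its intermediate extension, normalized so that the local system is in degree $0$. Let $r:\cF\to\cZ$ be the map $x\mapsto(x,Fx)$. It is induced by the Lang map, so it is smooth. Suppose that $w$ comes from $\bK^\circ$ and $(wF)^*\lambda=\lambda$. Then $r^*\Delta_{\lambda,w}$ is the usual local system on the Deligne--Lusztig variety of $w$, extended by zero, and we label so that
\begin{equation}\label{DL}
\textstyle\sum_i(-1)^iH^i(\cF,r^*\Delta_{\lambda,w})=R_w(\lambda).
\end{equation}

Let $\cH$ be the category of finite sums of even shifts of the $\IC_{\lambda,w}$, with the graded spaces $\Hom^\bullet$ as morphisms. Put $V=X(\bT)\otimes\CC$ and $S=\mathrm{Sym}(V)=H^*(\cZ_1)$, with $V$ in degree $2$. The morphism spaces are $S$-bimodules. Let $\Phi_\lambda$ be the set of roots $\alpha$ with $\lambda\circ\alpha^\vee=1$, let $W_\lambda^\circ$ be its Weyl group, and let $I_\lambda$ be the set of simple reflections for $\Phi_\lambda\cap\Phi^+$. A \emph{block} is a pair $b=(\lambda,x)$ with $x^{-1}(\Phi_\lambda\cap\Phi^+)\subseteq\Phi^+$. The objects $\IC_{\lambda,vx}$ with $v\in W^\circ_\lambda$ generate a subcategory $\cH_b$.

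The \emph{Soergel bimodules} for $(V,I_\lambda)$ are the summands of finite sums of even shifts of tensor products of the bimodules $S\otimes_{S^i}S$, $i\in I_\lambda$. The indecomposable ones are, up to shift, the $B_v$ with $v\in W_\lambda^\circ$. We have $B_1=S$, and $B_{v_0}=S\otimes_{S^{W^\circ_\lambda}}S$ for the longest element $v_0$. We use the following results from \cite[Sections 3--9, in particular Theorem 9.2]{LY}. They extend to case (II) by translating by $A$.

\begin{thm}[Lusztig and Yun]\label{LYthm}
\begin{enumerate}
\item There are no morphisms between distinct blocks and no morphisms of odd degree. If $X,Y\in\cH$ are pure of weight $0$ over a finite field, then $\Hom^i(X,Y)$ is pure of weight $i$.
\item $\cH_{(\lambda,x)}*\cH_{(\lambda',y)}$ lies in $\cH_{(\lambda,xy)}$ if $\lambda'=x^{-1}\lambda$, and is zero otherwise. If $(\lambda,x)$ is a block then $\IC_{\lambda,x}=\Delta_{\lambda,x}$, and up to even shifts
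$$\Delta_{\lambda,x}*\IC_{x^{-1}\lambda,w}\cong\IC_{\lambda,xw},\qquad \IC_{w\lambda,w}*\Delta_{\lambda,x}\cong\IC_{w\lambda,wx}.$$
\item Up to an even shift, $\MM=\Hom^\bullet(\IC_{\lambda,v_0},-)$ is a monoidal equivalence from $\cH_{(\lambda,1)}$ to the Soergel bimodules for $(V,I_\lambda)$. It takes $\IC_{\lambda,v}$ to a shift of $B_v$.
\item If $(\lambda,x)$ is a block, then $[\IC_{\lambda,vx}]=\sum_{y}P_{y,v}(1)[\Delta_{\lambda,yx}]$ in the Grothendieck group, where the $P_{y,v}$ are the Kazhdan--Lusztig polynomials of $W_\lambda^\circ$.
\end{enumerate}
\end{thm}

For a block $b=(\lambda,x)$, put $L_b(M)=\MM^{-1}(M)*\Delta_{\lambda,x}$. This is an equivalence from Soergel bimodules to $\cH_b$. If $\alpha:V\to V'$ is a linear or semilinear bijection, let ${}^\alpha M$ be $M$ with $\alpha(f)$ acting on each side as $f$ did.

Let $\varphi:\bK'\to\bK$ be a bijective morphism of algebraic groups which respects the Frobenius morphisms, tori and Borel subgroups; an example is $F$. Pullback by $\varphi$ is a monoidal equivalence $\Sigma:\cH\to\cH'$. With $\alpha(\mu)=\mu\circ\varphi$, it satisfies:
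\begin{equation}\label{sym}
\Sigma \text{ is $\alpha$-semilinear for both actions of $S$, and }\ \Sigma\IC_{\lambda,w}\cong\IC_{\alpha\lambda,\alpha w\alpha^{-1}}.
\end{equation}
Any equivalence with this property satisfies $\MM(\Sigma X)\cong{}^\alpha\MM(X)$, since it preserves the object which represents $\MM$. The same applies to conjugation by $\Delta_{\lambda,x}$, with $\alpha=x$, because the two actions of $S$ on the stratum of $x$ differ by $x$. So we may fix homogeneous natural isomorphisms
\begin{equation}\label{isos}
\begin{gathered}
L_{(\lambda,x)}(M)*L_{(x^{-1}\lambda,y)}(N)\cong L_{(\lambda,xy)}(M\otimes{}^xN),\\
L_{(\lambda,1)}(S)\cong\IC_{\lambda,1},\qquad \Sigma L_b(M)\cong L_{\alpha b}({}^\alpha M),
\end{gathered}
\end{equation}
where tensor products are over $S$. We require no compatibilities among them. The next lemma shows that all compatibilities hold up to scalars.

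\begin{lemma}\label{Schur}
Every homogeneous natural automorphism of the functor $(M_1,\dots,M_m)\mapsto M_1\otimes\dots\otimes M_m$ on Soergel bimodules is a scalar.
\end{lemma}
\begin{proof}
Each element of a Soergel bimodule $M$ is the image of $1\otimes1$ under a bimodule map $B_{v_0}\to M$. So a natural endomorphism is determined by the image of $1\otimes\dots\otimes1$ in $B_{v_0}^{\otimes m}$. This element spans the part of lowest degree. Hence an automorphism and its inverse both have degree at least $0$. They therefore have degree $0$, and are scalars.
\end{proof}

For $L\in\cH$, let $\cR(L)=H^*(\cF,r^*L)$, a graded $\bK^F$-module. Informally $\cR(L*X)$ is the cohomology of $L(x,y)\otimes X(y,Fx)$ on $\cF^2$. The substitution $y=Fx_0$ gives a natural isomorphism
$$\tau_X:\cR(L*X)\to\cR(F^*X*L).$$
We have $\tau_X\tau_{X'}=\tau_{X*X'}$, as both sides are given by the same substitution. For morphisms $e:F^*X*Y\to\one$ and $f:L'\to Y*L*X$, define
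$$[e,f]=\cR(e*1)\circ\tau_X\circ\cR(f):\ \cR(L')\to\cR(L).$$
By the naturality and multiplicativity of $\tau$,
\begin{equation}\label{comp}
[e,f]\circ[e',f']=[\,e\circ(1*e'*1),\ (1*f*1)\circ f'\,].
\end{equation}
We write $\int^{X,Y}$ for a coend. It is the direct sum over all $X$ and $Y$, modulo the relations which move a morphism in $X$ or $Y$ from one tensor factor to the other.

\begin{thm}\label{Trace}
If $L,L'\in\cH$ are supported on $\bK^\circ$, then $e\otimes f\mapsto[e,f]$ is an isomorphism
$$\int^{X,Y}\Hom^\bullet(F^*X*Y,\one)\otimes\Hom^\bullet(L',Y*L*X)\longrightarrow\Hom_{\bK^F}(\cR L',\cR L).$$
\end{thm}
\begin{proof}
The map $\kappa=(p_{12},p_{34},p_{23}):\cZ_4\to\cZ^3$ is smooth and representable, with fiber $\bB_n^2$. For a bounded constructible complex $N$ on $\cZ^2$, put
$$h(N)=\Hom^\bullet\bigl(p_{14}^*L',\kappa^*(N\boxtimes L)\bigr).$$
Define $\gamma:\cZ\to\cZ^2$ by $\gamma(x_1,x_2)=((x_1,x_2),(Fx_2,Fx_1))$, and put $\Omega=\gamma_*\CC[2d](d)$. Adjunction and proper base change give
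\begin{gather*}
h(Y\boxtimes X)=\Hom^\bullet(L',Y*L*X),\\
\Hom^\bullet(Y\boxtimes X,\Omega)=\Hom^\bullet(F^*X*Y,\one).
\end{gather*}

We first compute $h(\Omega)$. The base change of $\gamma$ along $(p_{12},p_{34})$ is
$$\gamma':[\bK\backslash(\bK\times\cF^2)]\to\cZ_4,\qquad(g,x_1,x_2)\mapsto(x_1,x_2,gFx_2,gFx_1),$$
where $\bK$ acts on $g$ by $F$-conjugation. By the K\"unneth formula and smooth base change, $\kappa^*(\Omega\boxtimes L)=\gamma'_*\gamma'^*p_{23}^*L[2d](d)$. The complex $\gamma'^*p_{14}^*L'$ vanishes unless $g\in\bK^\circ$, and by Lang's theorem that part of the source of $\gamma'$ is $[\bK^F\backslash\cF^2]$. Using Poincar\'e duality, we obtain
$$h(\Omega)=\Hom^\bullet_{\cF^2}(p_1^*r^*L',p_2^!r^*L)^{\bK^F}=\Hom_{\bK^F}(\cR L',\cR L).$$
Under these identifications $h(e)(f)=[e,f]$. Indeed, both maps pull a class back along $p_1$, apply the composite
$$L'(x_1,Fx_1)\xrightarrow{f}Y(x_1,x_2)\otimes L(x_2,Fx_2)\otimes X(Fx_2,Fx_1)\xrightarrow{e}L(x_2,Fx_2)[2d],$$
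and integrate over $x_1$.

Now work over a large finite field, over which each $\IC_{\lambda,w}$ is pure of weight $0$. The \emph{pure part} of a graded Frobenius module is the sum over $i$ of its parts of degree $i$ and weight $i$. The module is \emph{pure} if it equals its pure part. Let $P$ be the sum of all exterior products of two complexes $\IC_{\lambda,w}$, and let $\mathcal A=\End^\bullet(P)$. Call a mixed complex $N$ \emph{good} if $\Hom^\bullet(P,N)$ is pure. We claim that for good $N$, the natural map
\begin{equation}\label{claim}
\Hom^\bullet(P,N)\otimes_{\mathcal A}h(P)\longrightarrow h(N)_{\rm pure}
\end{equation}
is bijective. Note that $h(P)$ is pure and $\Omega$ is good, by Theorem \ref{LYthm}(1). Also $h(\Omega)$ is pure, since $r$ is smooth and $\cF$ is proper. So the claim for $N=\Omega$ is the theorem.

If $N$ is good, then $h^i(N)$ has weights at least $i$. To see this, write $h(N)=\Hom^\bullet(Q,N\boxtimes L)$, where $Q=\kappa_!p_{14}^*L'[2m](m)$ and $m=2\dim\bB$. The complex $Q$ has weights at most $0$. By \cite[Section 5]{BBD} it is therefore a successive extension of shifted and twisted exterior products of three complexes $\IC_{\lambda,w}$, each pure of weight at most $0$. For these the assertion follows from the K\"unneth formula and Theorem \ref{LYthm}(1).

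Being equivariant cohomology of a constructible complex, $\Hom^\bullet(P,N)$ is finitely generated over $\mathcal A$. Choose a finite-dimensional graded Frobenius-stable subspace $D$ generating it. The evaluation map $N_0=D\otimes P\to N$ is Frobenius invariant, and so is defined over the finite field \cite[5.1.2]{BBD}. Complete it to a triangle $N'\to N_0\to N$. Then
$$0\to\Hom^\bullet(P,N')\to\Hom^\bullet(P,N_0)\to\Hom^\bullet(P,N)\to0$$
is exact, so $N'$ is good. By the weight bound, the map $h^i(N)\to h^{i+1}(N')$ vanishes in weight $i$. Hence
$$h(N')_{\rm pure}\to h(N_0)\to h(N)_{\rm pure}\to0$$
is exact. The map \eqref{claim} is bijective for $N_0$, so it is surjective for $N$. It is thus surjective for every good complex, including $N'$. Right exactness of the tensor product now shows that it is injective for $N$.
\end{proof}

All the maps $[e,f]$ have even degree. So each irreducible character of $\bK^F$ occurs in the modules $\cR(L)$ in degrees of one parity only.

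\section{Galois action on the Hecke category}\label{Rational}

A discontinuous automorphism of $\overline\QQ_\ell$ does not act on $\ell$-adic sheaves in general. We show that it does act on $\cH$, by describing morphisms with algebraic cycles in the manner of \cite{CH}.

Let $w$ be a simple reflection or have length zero, and let $P_w$ be the closure of $\bB w\bB$. The stratum of $w$ in $\cZ$ has a connected \'etale cover with group $\bT[n]$. Let $\tilde P_w$ be the normalization of $P_w$ in the corresponding cover of $\bB w\bB$. This cover is tame, and the boundary is empty or a smooth divisor. By Abhyankar's lemma $\tilde P_w$ is smooth, and the reduced preimage of each double coset is a torsor under a quotient of $\bT[n]$.

For a sequence $\bw=(w_1,\dots,w_m)$ of such elements, the stack
$$Z_\bw=[\bB_n\backslash\tilde P_{w_1}\times^{\bB_n}\dots\times^{\bB_n}\tilde P_{w_m}/\bB_n]$$
is smooth, and it is proper over $\cZ$. Let $C_\bw$ be the direct image of its constant sheaf. Then $C_{(w)}=\bigoplus_\lambda\IC_{\lambda,w}$, $C_{(1)}=\one$, and $C_\bw*C_{\bw'}=C_{\bw\bw'}$. If $\bw$ is a reduced expression of $w$, then $\IC_{\lambda,1}*C_\bw$ is the sum of $\IC_{\lambda,w}$ and shifts of objects $\IC_{\lambda,y}$ with $y<w$. So $\cH$ is obtained from the $C_\bw$ by taking shifts, sums and summands. We choose lifts of $F$ to the varieties $\tilde P_w$, and use them to identify $F^*C_\bw$ with $C_{F^{-1}(\bw)}$.

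Up to reindexing, $\Hom^\bullet(C_\bw,C_{\bw'})$ is the Borel--Moore homology of $Z_\bw\times_\cZ Z_{\bw'}$, and composition is convolution \cite[Section 8.6]{CG}. Call a morphism \emph{rational} if it is the class of an algebraic cycle with coefficients in $\QQ$. Cycles on these quotient stacks are understood as in \cite{EG1,Vi}. Cycle classes are preserved by exterior product, smooth pullback, refined intersection and proper pushforward. Hence rational morphisms are closed under composition and under $*$. They are also preserved by $F^*$, since a universal homeomorphism changes fundamental classes only by powers of $p$.

\begin{lemma}\label{Cycles}
The rational morphisms are a $\QQ$-form of $\Hom^\bullet(C_\bw,C_{\bw'})$.
\end{lemma}
\begin{proof}
Let $(w_1,\dots,w_m)$ now denote $\bw$ followed by the inverse of $\bw'$. The fiber product is the quotient by $\bB_n$ of the fiber of $\tilde P_{w_1}\times^{\bB_n}\dots\times^{\bB_n}\tilde P_{w_m}$ over $1\in\bK$. Let $E$ be the coarse space of this fiber. The homology and Chow groups in question are the $\bT$-equivariant ones of $E$. The variety $E$ is finite over the projective variety $\bar E$ of sequences $(y_0,\dots,y_m)$ in $\bK/\bB$ such that $y_0=y_m=\bB$ and $y_{i-1}^{-1}y_i\subseteq P_{w_i}$.

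Following Deodhar \cite{De}, stratify $\bar E$ by the relative positions of all pairs $(y_0,y_i)$ and $(y_{i-1},y_i)$. On a stratum, choose $y_{m-1},y_{m-2},\dots$ in turn. Given $y_i$, either $y_{i-1}$ is determined, or it ranges over a projective line with one or two points removed, namely $y_i$ and the point nearest to $y_0$. Such bundles are trivial over an affine base with trivial Picard group. So each stratum has the form $\mathbb A^a\times\mathbb G_m^b$. Its reduced preimage in $E$ is a torsor under an abelian group of order prime to $p$. By Kummer theory, each component $D$ of this preimage again has the form $\mathbb A^a\times\mathbb G_m^b$.

Thus $H^j(D)$ has weight $2j$. By the Leray spectral sequence, the pure part of $H_\bT^*(D)$ is the image of $S$, so it is spanned by cycle classes. Now apply the exact sequence of an open subset and its complement, noting that cycles on an open subset extend by closure. By induction on the strata, the weight $-i$ part of the $i$th equivariant Borel--Moore homology of $E$ is spanned by cycle classes. By Theorem \ref{LYthm}(1) this is all of the homology. So the rational morphisms span.

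The torus $\bT$ has finitely many fixed points on $E$. Let $S_\QQ=\mathrm{Sym}(X(\bT)\otimes\QQ)$. The homology of $E$ is torsion-free over $S$ by Theorem \ref{LYthm}(3), and by localization the classes of the fixed points form a basis of it over $\mathrm{Frac}(S)$. By localization for Chow groups \cite[Theorem 1]{EG2}, a rational morphism has coordinates in $\mathrm{Frac}(S_\QQ)$. Since $\mathrm{Frac}(S_\QQ)\otimes_\QQ\CC\to\mathrm{Frac}(S)$ is injective, rational morphisms which are independent over $\QQ$ are independent over $\CC$.
\end{proof}

\begin{lemma}\label{Gal}
Each $\sigma\in\Aut(\CC)$ defines a semilinear monoidal autoequivalence $\Sigma$ of $\cH$ commuting with $F^*$. It satisfies \eqref{sym}, with $\alpha=1\otimes\sigma$ on $V$ and $\alpha\lambda=\sigma\circ\lambda$. For $L$ supported on $\bK^\circ$, the rule $[e,f]\mapsto[\Sigma e,\Sigma f]$ is a ring isomorphism
$$\End_{\bK^F}(\cR L)\to\End_{\bK^F}(\cR\Sigma L)$$
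which takes the $\chi$-isotypic projector to the ${}^\sigma\chi$-isotypic projector.
\end{lemma}
\begin{proof}
Let $\Sigma$ fix each $C_\bw$ and each rational morphism, and act on scalars by $\sigma$. This is well defined by Lemma \ref{Cycles}. It respects composition, $*$ and $F^*$, and it extends to summands by acting on idempotents. The rational form of $\End^\bullet(\one)$ is $\QQ[\bT[n]]\otimes S_\QQ$. This gives the semilinearity in \eqref{sym}, and shows that $\Sigma\IC_{\lambda,1}=\IC_{\sigma\circ\lambda,1}$. The rest of \eqref{sym} follows by induction on the length of $w$, from the decomposition of $\IC_{\lambda,1}*C_\bw$. Theorem \ref{Trace} and \eqref{comp} give the ring isomorphism.

For the last assertion we may take $L$ to be a sum of objects $C_\bw$, so that $\Sigma L=L$. Then $\End_{\bK^F}(\cR L)$ is spanned by maps $[e,f]$ in which $X$ and $Y$ are of the form $C_\bw$, and $e$ and $f$ are rational. Now $\cR(C_\bw)$ is the cohomology of the smooth proper Deligne--Mumford stack $Z_\bw\times_\cZ\cF$. Since $r$ is smooth, $\cR(f)$ and $\cR(e*1)$ are given by algebraic correspondences with rational coefficients. The map $\tau_X$ is pullback along a morphism. Let $\str$ denote the alternating trace. By the Lefschetz formula, $\str(g[e,f])$ is an intersection number, and so is rational, for every $g\in\bK^F$. Therefore
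$$\str(g\,\Sigma t)=\sigma(\str(g\,t))\qquad\text{for all }t\in\End_{\bK^F}(\cR L).$$
Let $t$ be the projector of a constituent $\chi$. As $\chi$ occurs in one parity only, $g\mapsto\str(gt)$ is a nonzero integer multiple of $\chi$. The element $\Sigma t$ is a primitive central idempotent, and the displayed formula shows that it belongs to ${}^\sigma\chi$.
\end{proof}

\section{Jordan decomposition of characters}\label{Jord}

Consider a triple $\bt=(V,I,\phi)$, where $I$ is the set of simple reflections of a Weyl group acting on $V$, and $\phi\in\mathrm{GL}(V)$ normalizes $I$. Let $\cT_\bt$ be the category whose objects are the Soergel bimodules for $(V,I)$, with
$$\cT_\bt(M',M)=\int^{X,Y}\Hom({}^\phi X\otimes Y,S)\otimes_\CC\Hom(M',Y\otimes M\otimes X)$$
and with composition given by the formula \eqref{comp}. This is a twisted horizontal trace, as in \cite{BPW}. A bimodule map gives a morphism in $\cT_\bt$ on taking $X=Y=S$. A linear or semilinear isomorphism $\alpha$ of triples gives an isomorphism $M\mapsto{}^\alpha M$ of these categories, and this is strictly functorial in $\alpha$.

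For a finite group $A$ of linear automorphisms of $\bt$, let $\cT_\bt\rtimes A$ have the same objects, and morphism spaces $\bigoplus_{a\in A}\cT_\bt(M',{}^aM)$. The composite of $t$ in the summand $a$ and $t'$ in the summand $a'$ is ${}^{a'}t\circ t'$. Let $\Irr(\bt,A)$ be the set of isomorphism classes of simple modules of this category, a module being a linear functor to vector spaces. A linear character $\xi$ of $A$ acts on $\Irr(\bt,A)$ by multiplying the action of the summand $a$ by $\xi(a)$. Let $u_a\in\cT_\bt(S,{}^aS)$ be given by the bimodule map with $1\mapsto1$. These elements multiply according to the group law of $A$.

Call a block $b=(\lambda,w)$ \emph{admissible} if $w$ comes from $\bK^\circ$ and $\phi_b=(wF)^*$ fixes $\lambda$. It then defines a triple $\bt_b=(V,I_\lambda,\phi_b)$. Write $\cT_b$ for the category of this triple, and put $\cR_b=\cR\circ L_b$. For admissible $b$ and $b'=(\lambda',w')$, let
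$$A(b,b')=\{x\in W\mid x\lambda=\lambda',\ (\lambda',x)\text{ is a block},\ w'=xwF(x)^{-1}\}.$$
Its elements are isomorphisms $\bt_b\to\bt_{b'}$. Put $A_b=A(b,b)$. In case (II) the only admissible block is $(1,1)$, and $A_b=A$.

In what follows, $\doteq$ denotes equality up to a nonzero scalar which is independent of the bimodules and the morphisms involved.

\begin{lemma}\label{Psi}
There are linear maps
$$\Psi_x:\cT_{b'}(M',{}^xM)\to\Hom_{\bK^F}(\cR_{b'}M',\cR_bM),\qquad x\in A(b,b'),$$
whose sum over $x$ is an isomorphism, and which satisfy $\Psi_x(t)\Psi_{x'}(t')\doteq\Psi_{x'x}({}^{x'}t\circ t')$ for $x'\in A(b',b'')$.
\end{lemma}
\begin{proof}
Apply Theorem \ref{Trace} to $L=L_b(M)$ and $L'=L_{b'}(M')$. The coend splits according to the blocks of its two variables. By Theorem \ref{LYthm}(2), the only pairs of blocks which contribute are $(w^{-1}\lambda,F(x)^{-1})$ and $(\lambda',x)$, with $x\in A(b,b')$. Write their objects as
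$$\tilde X=L_{(w^{-1}\lambda,F(x)^{-1})}({}^{(xw)^{-1}}X),\qquad\tilde Y=L_{(\lambda',x)}(Y).$$
Since $x\phi_b=\phi_{b'}x$, the isomorphisms \eqref{isos} give
$$\tilde Y*L*\tilde X\cong L_{b'}(Y\otimes{}^xM\otimes X),\qquad F^*\tilde X*\tilde Y\cong L_{(\lambda,1)}\bigl({}^{x^{-1}}({}^{\phi_{b'}}X\otimes Y)\bigr).$$
These identify the summand indexed by $x$ with $\cT_{b'}(M',{}^xM)$, and this defines $\Psi_x$. By Lemma \ref{Schur}, any other homogeneous natural identifications change $\Psi_x$ only by a scalar.

Let $t=e\otimes f$ and $t'=e'\otimes f'$; we omit twists from the notation. By \eqref{comp}, $\Psi_x(t)\Psi_{x'}(t')=[\tilde e,\tilde f]$, where $\tilde f$ is composed of the images of $f'$ and $f$ and of isomorphisms \eqref{isos}. Move $f$ past these isomorphisms by naturality. Then $\tilde f$ is the image of $(1\otimes f\otimes1)f'$, followed by an isomorphism natural in $Y',Y,M,X,X'$. Treat $\tilde e$ in the same way. The isomorphism left between $e'$ and $e$ is a natural automorphism of a tensor product, hence a scalar. So, up to a scalar, $\tilde e$ is an isomorphism natural in $X,X',Y',Y$, followed by the image of $e(1\otimes e'\otimes1)$. The element $\Psi_{x'x}({}^{x'}t\circ t')$ has the same description, with possibly different natural isomorphisms. By Lemma \ref{Schur} the two agree up to a scalar.
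\end{proof}

Let $\cE(b)$ be the set of irreducible constituents of the modules $\cR_b(M)$. By \eqref{DL}, Theorem \ref{LYthm}(4), and the parity statement after Theorem \ref{Trace}, each $\chi$ has a sign $\epsilon_\chi$ such that
\begin{equation}\label{mult}
\langle\chi,\cR_b(B_v)\rangle=\epsilon_\chi\sum_{y\in W_\lambda^\circ}P_{y,v}(1)\langle\chi,R_{yw}(\lambda)\rangle\qquad(v\in W_\lambda^\circ).
\end{equation}
The left side is the total multiplicity, without signs. The matrix $(P_{y,v}(1))$ is unitriangular, so $\cE(b)$ is the set of constituents of the $R_{yw}(\lambda)$.

Now choose $\rho\in\cE(b)$ with $\langle\rho,R_w(\lambda)\rangle=1$ or $-1$, so that $\rho$ occurs once in $\cR_b(S)$. Each $\Psi_a(u_a)$ is invertible, and hence acts on this constituent by a nonzero scalar. \emph{We rescale the maps $\Psi_a$, $a\in A_b$, so that these scalars are $1$.} Evaluating on the $u_a$ shows that the scalars in Lemma \ref{Psi} are then $1$ for $x,x'\in A_b$. So $\cR_b$ becomes a fully faithful functor from $\cT_b\rtimes A_b$ to $\bK^F$-modules, and we obtain a bijection
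$$j_{b,\rho}:\cE(b)\longrightarrow\Irr(\bt_b,A_b).$$
It takes $\chi$ to the functor which sends $M$ to the multiplicity space of $\chi$ in $\cR_b(M)$. This is the simple module on which the $\chi$-isotypic projectors act as the identity.

\begin{lemma}\label{Natural}
\begin{enumerate}
\item If $x\in A(b,b')$, then $\cE(b)=\cE(b')$ and $j_{b',\rho}=x\circ j_{b,\rho}$.
\item Let $\Sigma$ be pullback by a morphism $\varphi$ as in \eqref{sym}, or the equivalence of Lemma \ref{Gal}. Write $\Sigma\chi$ for $\chi\circ\varphi$ or ${}^\sigma\chi$, respectively. Then $j_{\alpha b,\Sigma\rho}(\Sigma\chi)=\alpha(j_{b,\rho}(\chi))$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (2), consider the maps $[e,f]\mapsto[\Sigma e,\Sigma f]$. They take $\chi$-isotypic projectors to $\Sigma\chi$-isotypic projectors. For $\sigma$ this is Lemma \ref{Gal}. For $\varphi$ it holds because the maps are conjugation by the isomorphisms which $\varphi$ induces in cohomology. Identify $\Sigma L_b(M)$ with $L_{\alpha b}({}^\alpha M)$ by \eqref{isos}. Then $\Sigma$ turns the natural identifications used to define $\Psi_a$ into identifications which may be used to define $\Psi_{a'}$, where $a'=\alpha a\alpha^{-1}$. By Lemma \ref{Schur},
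$$\Sigma\Psi_a(t)\doteq\Psi_{a'}({}^\alpha t).$$
Take $t=u_a$. Under ${}^\alpha S\cong S$ we have ${}^\alpha u_a=u_{a'}$, so both sides act as the identity on the constituent $\Sigma\rho$. Hence the scalar is $1$, which proves (2).

For (1), Lemma \ref{Psi} shows that $i_M=\Psi_x(\mathrm{id}):\cR_{b'}({}^xM)\to\cR_b(M)$ is an isomorphism, and that
$$\Psi_a(t)\,i_{M'}\doteq\Psi_{xa}({}^xt)\doteq i_M\,\Psi_{xax^{-1}}({}^xt).$$
Taking $t=u_a$ and restricting to $\rho$ shows that the two outer terms are equal.
\end{proof}

\begin{lemma}\label{Twist}
\begin{enumerate}
\item In case (I), let $g\in\bG$ with $z=g^{-1}F(g)\in Z(\bG)$. Then $j_{b,\rho}(\chi\circ\ad g)=j_{b,\rho}(\chi)\,\omega_\lambda(z)^{\pm1}$, where $\omega_\lambda(z)$ is the character \eqref{omega} of $A_b$.
\item In case (II), $j_{b,\rho}(\nu\xi)=j_{b,\rho}(\nu)\,\xi^{\pm1}$ for $\xi\in\Irr(A)$.
\end{enumerate}
\end{lemma}
\begin{proof}
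For (1), choose $z_1\in\bT$ with $z_1^n=z$. It is central in $\bB_n$, and so gives an isomorphism $\zeta$ between translation by $z$ on $\cF$ and the identity. Then $r(gx)=(gx,gzFx)\cong(x,zFx)\cong r(x)$. So translation by $g$ defines an automorphism $\hat g$ of $\cR(L)$, natural in $L$, which twists the action of $\bG^F$ by $\ad g$.

We compare $\hat g\tau_X$ with $\tau_X\hat g$. The substitution $y=Fx_0$ commutes with $g$ up to $\zeta$. The two maps thus treat the factor $L(x,y)$ in the same way. On the factor $X(y,Fx)$, one of them uses equivariance under $gz$, while the other uses equivariance under $g$ together with $\zeta$ in both variables. So they differ by the action on $X$ of the central element $(z_1,z_1)\in\bB_n^2$.

On $\IC_{\lambda',y}$ this element acts by the scalar $\lambda'(z_1\,y(z_1)^{-1})^{\pm1}$, as one sees on the stratum of $y$. In the summand $a$ of Lemma \ref{Psi}, we have $\lambda'=w^{-1}\lambda$ and $y\in w^{-1}W^\circ_\lambda a^{-1}w$. Write $\lambda=\mu/n$ and $z_2=w(z_1)$, so that $z_2^n=z$. Then
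$$\lambda'(z_1\,y(z_1)^{-1})=(\mu-a\mu)(z_2)=\omega_\lambda(z)(a)^{-1},$$
since $W^\circ_\lambda$ moves $\mu/n$ only by sums of roots. So conjugation by $\hat g$ multiplies $\Psi_a(t)$ by $\omega_\lambda(z)(a)^{\pm1}$, which gives (1).

For (2), the components of $\cF$ are indexed by $A$, so $\xi$ is a locally constant function on $\cF$. Multiplication by it twists the action of $\bK^F$ on $\cR_b(M)$ by $\xi^{\pm1}$. The map $\Psi_a(t)$ translates the components by $a^{\pm1}$. So conjugation by $\xi$ multiplies it by $\xi(a)^{\pm1}$.
\end{proof}

\section{Proof of the main theorem}\label{Main}

Let $s\in\bG^{*F^*}$ be semisimple. Choose an $F^*$-stable maximal torus inside an $F^*$-stable Borel subgroup of $C^\circ_{\bG^*}(s)$, and an element $g\in\bG^*$ conjugating them into $\bT^*$ and $\bB^*$. Put $\lambda=gsg^{-1}$ and $\bH=C^\circ_{\bG^*}(\lambda)$. The Frobenius morphism transported to $\bH$ acts on $Y(\bT^*)$ as $(wF)^*$ for a unique $w\in W$, and $b=(\lambda,w)$ is an admissible block. We have $\cE(b)=\cE(\bG^F,s)$. The group $A=A_b$ is identified with $C_{\bG^*}(s)^{F^*}/C^\circ_{\bG^*}(s)^{F^*}$.

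Choose a pinning of $\bH$ stable under the transported Frobenius morphism. That morphism is then $cF_q$, where $c$ is pinned and $\phi_b=qc$ on $V$. Let $A$ act on $\bH$ by pinned automorphisms. Conjugation gives a homomorphism
$$C_{\bG^*}(s)^{F^*}\longrightarrow H_c\rtimes A,\qquad H_c=\bH_{\rm ad}^{cF_q}.$$
Changing the pinning changes it by an inner automorphism of the target. On identity components, pullback is a bijection on unipotent characters \cite[Proposition 7.10]{DL}. By Clifford theory it therefore identifies $\cE(C_{\bG^*}(s)^{F^*},1)$ with $\cE(H_c\rtimes A,1)$.

Let $\bK=\bH\rtimes A$, with Frobenius morphism $F'=c^{-1}F_q$. In the same way $\cE(\bK^{F'},1)=\cE(H_{c^{-1}}\rtimes A,1)$. This group is in case (II). Let $\bt'$ be its triple, and let
$$j':\cE(\bK^{F'},1)\to\Irr(\bt',A)$$
be the bijection normalized by the trivial character. The space underlying $\bt'$ is the dual space $V^*$. On it, $F'^*$ is $q$ times the contragredient action of $c$. The finite group $\langle W^\circ_\lambda,A,c\rangle$ preserves a lattice in $V$, so there is an isomorphism $\beta:V\to V^*$ equivariant for this group. It is an $A$-equivariant isomorphism $\bt_b\to\bt'$.

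The bijection $\Irr(\bt_b,A)\to\Irr(\bt',A)$ induced by $\beta$ is independent of $\beta$. Indeed, two choices differ by an element of the centralizer of $\langle W^\circ_\lambda,A,c\rangle$ in $\mathrm{GL}(V)$. This centralizer is a product of complex general linear groups. It has no proper subgroup of finite index, so it acts trivially on the finite set $\Irr(\bt_b,A)$.

For a semisimple character $\rho\in\cE(\bG^F,s)$, we now define
\begin{equation}\label{Jdef}
J_{s,\rho}=\iota^{-1}\circ j'^{-1}\circ\beta\circ j_{b,\rho}:\ \cE(\bG^F,s)\longrightarrow\cE(C_{\bG^*}(s)^{F^*},1),
\end{equation}
with $\iota$ as in Lemma \ref{Invert}. We put $J_s=J_{s,\rho_s}$. As usual, $\varepsilon_\bG$ denotes $(-1)$ raised to the $\FF_q$-rank of $\bG$.

\begin{thm}\label{MainThm}
Let $\bG$ be any connected reductive group over $\FF_q$, with a fixed Gelfand--Graev character $\Gamma$. The bijections $J_s$ do not depend on the choice of $g$, and $J_s(\rho_s)=1$. If $\chi\in\cE(\bG^F,s)$ and $\nu=J_s(\chi)$, then the following hold.
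\begin{enumerate}
\item For every $F^*$-stable maximal torus $\bS^*$ containing $s$, with dual torus $\bS$,
$$\langle\chi,R_\bS^\bG(\hat s)\rangle=\varepsilon_\bG\,\varepsilon_{C^\circ_{\bG^*}(s)}\,\langle\Res\nu,R_{\bS^*}^{C^\circ_{\bG^*}(s)}(1)\rangle.$$
\item $J_{hsh^{-1}}(\chi)={}^h\nu$ for all $h\in\bG^{*F^*}$.
\item If $t\in\bG$ and $z=t^{-1}F(t)$ is central, then $J_s(\chi\circ\ad t)=\nu\,\omega_s(z)^{\pm1}$.
\item Let $\varphi$ be a bijective endomorphism of $\bG$ which commutes with $F$ and stabilizes $\bT$, $\bB$ and $\Gamma$. Let $\varphi^*$ be a dual endomorphism commuting with $F^*$. Then $J_{\varphi^*(s)}(\chi\circ\varphi)\circ\varphi^*=\nu$.
\item For every $\sigma\in\Aut(\CC)$,
$$J_{s^k}({}^\sigma\chi)={}^\sigma\nu\cdot\omega_s(z_\sigma).$$
\end{enumerate}
Consequently ${}^\sigma\chi=\chi$ if and only if $(s,\nu)$ is $\bG^{*F^*}$-conjugate to $(s^k,{}^\sigma\nu\,\omega_s(z_\sigma))$. In particular, $\chi$ is real-valued if and only if some $h\in\bG^{*F^*}$ satisfies
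$$hsh^{-1}=s^{-1}\quad\text{and}\quad{}^h\nu=\begin{cases}\bar\nu\cdot\omega_s(\eta(-1))&\text{if }q\equiv3\pmod4,\\ \bar\nu&\text{otherwise.}\end{cases}$$
\end{thm}
\begin{proof}
We first show that \eqref{Jdef} is natural. Let $\alpha$ be either an element of $A(b,b_1)$, or the map $\mu\mapsto\mu\circ\varphi$ with $b_1=\alpha b$. In the second case we do not yet assume that $\varphi$ fixes $\Gamma$. Use the subscript $1$ for objects attached to $b_1$. By the isogeny theorem, $\alpha$ defines a pinned bijective morphism $\bK\to\bK_1$ which intertwines $(c,A)$ and $(c_1,A_1)$. It acts on characters of the tori by the transpose $\alpha^T$.

Each of the four maps in \eqref{Jdef} is compatible with $\alpha$. For $j_{b,\rho}$ and $j'$ this is Lemma \ref{Natural}, and for $\iota$ it is Lemma \ref{Invert}. For $\beta$ it holds because $\alpha^T\beta_1\alpha$ is a permitted choice of $\beta$. The identifications with the centralizers are also compatible, since conjugation and $\varphi^*$ carry stable pinnings to stable pinnings.

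Any other choice of $g$ has the form $\dot xgh$, with $h\in C^\circ_{\bG^*}(s)^{F^*}$ and $\dot x$ a representative of some $x\in A(b,b_1)$. So $J_{s,\rho}$ is independent of $g$. Statement (2) follows on using $gh^{-1}$ for the element $hsh^{-1}$. Using $\varphi^*(g)$ for the element $\varphi^*(s)$, we obtain
\begin{equation}\label{aut}
J_{\varphi^*(s),\,\rho\circ\varphi}(\chi\circ\varphi)\circ\varphi^*=J_{s,\rho}(\chi).
\end{equation}
If $\varphi$ fixes $\Gamma$, then $\rho_s\circ\varphi=\rho_{\varphi^*(s)}$, and this gives (4).

For (1), the characters $\chi$ and $\iota(\nu)$ correspond to the same simple module. Compare its dimensions at the objects $B_v$, using \eqref{mult} for $\bG$ and for $\bK$. This gives a sign $\epsilon$ such that, for all $y\in W^\circ_\lambda$,
$$\langle\chi,R_{yw}(\lambda)\rangle=\epsilon\langle\iota(\nu),R_y(1)\rangle=\epsilon\langle\Res\nu,R_{y^{-1}}(1)\rangle.$$
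On the torus in the last term, Frobenius acts as $y^{-1}\phi_b$, which is conjugate under $W^\circ_\lambda$ to $\phi_by^{-1}=(ywF)^*$. So (1) holds with the sign $\epsilon$. Since regular characters are uniform, $\chi(1)$ and $\nu(1)$ are positive multiples of
$$\varepsilon_\bG\sum_{\bS^*}\varepsilon_{\bS^*}\langle\chi,R_\bS^\bG(\hat s)\rangle\quad\text{and}\quad\varepsilon_{C^\circ_{\bG^*}(s)}\sum_{\bS^*}\varepsilon_{\bS^*}\langle\Res\nu,R_{\bS^*}^{C^\circ_{\bG^*}(s)}(1)\rangle,$$
respectively. Hence $\epsilon=\varepsilon_\bG\varepsilon_{C^\circ_{\bG^*}(s)}$.

If $\chi=\rho_s$, the multiplicities $\langle\iota(\nu),R_y(1)\rangle$ are equal and nonzero. Averaging over $y$ shows that $\iota(\nu)$ lies over the trivial character, so it is some $\xi\in\Irr(A)$. By Lemma \ref{Twist}(2), $u_a$ acts on $j'(\xi)$ by $\xi(a)^{\pm1}$. It acts on $j_{b,\rho_s}(\rho_s)$ by $1$, so $\xi=1$ and $J_s(\rho_s)=1$. Statement (3) follows from Lemmas \ref{Twist} and \ref{Invert}.

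We turn to (5). The elements $s$ and $s^k$ have the same centralizer, so we may use the same $g$, $\bK$ and $\beta$ for both. We take $\beta$ to be defined over $\QQ$, so that it commutes with $\sigma$. Lemma \ref{Natural}(2), applied to $\bG$ and to $\bK$, and Lemma \ref{Invert} then give
$$J_{s^k,\,{}^\sigma\rho_s}({}^\sigma\chi)={}^\sigma\nu.$$
Let $t$ be as in Lemma \ref{GG}, and apply \eqref{aut} to $\varphi=\ad t$, whose dual is the identity. We get $J_{s^k}({}^\sigma\chi\circ\ad t)={}^\sigma\nu$. Since $z_\sigma^2=1$ and $k$ is odd, we have $\omega_{s^k}(z_\sigma)^{\pm1}=\omega_s(z_\sigma)$. Now (5) follows from (3).

Finally, two series meet only if their semisimple elements are conjugate. By (2), two pairs therefore label the same character exactly when they are conjugate, which gives the criterion for ${}^\sigma\chi=\chi$. For complex conjugation we have $k=-1$, and $-1$ is a nonsquare in $\FF_q$ exactly when $q\equiv3\pmod4$.
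\end{proof}

\noindent{\bf Remarks.} The factor $\omega_s(z_\sigma)$ cannot be removed. For $\mathrm{SL}_2(q)$ with $q$ an odd nonsquare, the characters of degree $(q\pm1)/2$ are irrational, while the unipotent characters labelling them are rational. The factor is trivial when $C_{\bG^*}(s)^{F^*}\subseteq C^\circ_{\bG^*}(s)$, and then (5) becomes the formula of \cite{SV1,SV2,SFTV}. It is also trivial for all $s$ when $q$ is a square or $\eta(-1)=1$. So a Galois-equivariant Jordan decomposition exists for all special orthogonal groups, as anticipated in \cite[1.11]{SFT}, for simple groups of type $E_6$, and for $\mathrm{Spin}_N$ with $N\equiv0,1,2,7\pmod8$. In general, Theorem \ref{MainThm} reduces the fields of values of all irreducible characters to a question on extensions of unipotent characters, for which see \cite{DuMa}.

For classical groups with connected center, property (1) forces $J_s$ to be the bijection of \cite{DM90}. We have not compared the two in the exceptional cases where (1) leaves a choice, and we do not treat the Suzuki and Ree groups.

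\begin{thebibliography}{99}

\bibitem{AM} P. Arote and M. Mishra, Pinned Jordan decomposition and Harish-Chandra induction for finite reductive groups, arXiv:2605.03036.

\bibitem{BBD} A. Beilinson, J. Bernstein and P. Deligne, Faisceaux pervers, \emph{Ast\'erisque} 100 (1982).

\bibitem{BPW} A. Beliakova, K. Putyra and S. Wehrli, Quantum link homology via trace functor I, \emph{Invent. Math.} 215 (2019).

\bibitem{BN} D. Ben-Zvi and D. Nadler, The character theory of a complex group, arXiv:0904.1247.

\bibitem{Bo} C. Bonnaf\'e, Sur les caract\`eres des groupes r\'eductifs finis \`a centre non connexe, \emph{Ast\'erisque} 306 (2006).

\bibitem{CG} N. Chriss and V. Ginzburg, \emph{Representation Theory and Complex Geometry}, Birkh\"auser, 1997.

\bibitem{CH} A. Corti and M. Hanamura, Motivic decomposition and intersection Chow groups I, \emph{Duke Math. J.} 103 (2000).

\bibitem{DL} P. Deligne and G. Lusztig, Representations of reductive groups over finite fields, \emph{Ann. of Math.} 103 (1976).

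\bibitem{De} V. Deodhar, On some geometric aspects of Bruhat orderings I, \emph{Invent. Math.} 79 (1985).

\bibitem{DM90} F. Digne and J. Michel, On Lusztig's parametrization of characters of finite groups of Lie type, \emph{Ast\'erisque} 181--182 (1990).

\bibitem{DM20} F. Digne and J. Michel, \emph{Representations of Finite Groups of Lie Type}, 2nd ed., Cambridge Univ. Press, 2020.

\bibitem{DuMa} O. Dudas and G. Malle, Rationality of extended unipotent characters, \emph{Represent. Theory} 28 (2024).

\bibitem{EG1} D. Edidin and W. Graham, Equivariant intersection theory, \emph{Invent. Math.} 131 (1998).

\bibitem{EG2} D. Edidin and W. Graham, Localization in equivariant intersection theory and the Bott residue formula, \emph{Amer. J. Math.} 120 (1998).

\bibitem{Et} A. Eteve, Jordan decomposition, categorical traces and Deligne--Lusztig theory, arXiv:2501.04113.

\bibitem{GRV} D. Gaitsgory, N. Rozenblyum and Y. Varshavsky, Applications of (higher) categorical trace II: Deligne--Lusztig theory, arXiv:2603.26957.

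\bibitem{Lu84} G. Lusztig, \emph{Characters of Reductive Groups over a Finite Field}, Princeton Univ. Press, 1984.

\bibitem{Lu88} G. Lusztig, On the representations of reductive groups with disconnected centre, \emph{Ast\'erisque} 168 (1988).

\bibitem{Lu15} G. Lusztig, Unipotent representations as a categorical centre, \emph{Represent. Theory} 19 (2015).

\bibitem{LY} G. Lusztig and Z. Yun, Endoscopy for Hecke categories, character sheaves and representations, \emph{Forum Math. Pi} 8 (2020), e12; revised version, arXiv:1904.01176.

\bibitem{Ma} G. Malle, Extensions of unipotent characters and the inductive McKay condition, \emph{J. Algebra} 320 (2008).

\bibitem{Ru} L. Ruhstorfer, The inductive Galois--McKay conjecture for groups of Lie type C, arXiv:2611.34497.

\bibitem{SFT} A. A. Schaeffer Fry and J. Taylor, Galois automorphisms and classical groups, arXiv:2005.14088.

\bibitem{SFTV} A. A. Schaeffer Fry, J. Taylor and C. R. Vinroot, Galois automorphisms and a unique Jordan decomposition in the case of connected centralizer, arXiv:2310.00237.

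\bibitem{Sp} B. Sp\"ath, Extensions of characters in type D and the inductive McKay condition, II, arXiv:2304.07373.

\bibitem{SV1} B. Srinivasan and C. R. Vinroot, Jordan decomposition and real-valued characters of finite reductive groups with connected center, arXiv:1408.1910.

\bibitem{SV2} B. Srinivasan and C. R. Vinroot, Galois group action and Jordan decomposition of characters of finite reductive groups with connected center, arXiv:1808.07116.

\bibitem{Vi} A. Vistoli, Intersection theory on algebraic stacks and on their moduli spaces, \emph{Invent. Math.} 97 (1989).

\end{thebibliography}

\end{document}
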